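\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^3}
\DeclareMathOperator{\Rop}{Rop}
\DeclareMathOperator{\lat}{lat}
\DeclareMathOperator{\Cr}{cr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the ropelength of composite and satellite knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the ropelength of a connected sum is comparable to the sum of the ropelengths of its factors, and that the ropelength of a satellite is at least a fixed multiple of that of its companion. The constants are universal, and the same holds for minimal length in the cubic lattice. The main new tool is a cell decomposition of space, adapted to a given curve, whose edges have total length linear in the length of the curve. It is built by confining the curve to necklaces of boxes at all scales where it is nearly straight.

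\medskip
\centering Mathematics Subject Classification (2020): 57K10, 53A04, 28A75
\end{abstract}

\section{Introduction}

The amount of rope needed to tie a knot became the subject of a variational problem in the work of Litherland, Simon, Durumeric, and Rawdon \cite{LSDR} and of Gonzalez and Maddocks \cite{GM}. Shortest configurations exist in every knot class \cite{CKS02,GMSvdM}, but their lengths are hard to estimate from below. All knots in this paper are tame, and $\Sph=\R^3\cup\{\infty\}$.

\begin{definition}[\textbf{Ropelength and lattice length}]
The \emph{thickness} of a simple closed curve is the infimum of the circumradii of all triples of distinct points on it. The \emph{ropelength} $\Rop(K)$ of a knot type $K$ is the infimum of length divided by thickness over all curves of type $K$. The \emph{lattice length} $\lat(K)$ is the least number of unit edges of a polygon of type $K$ in the cubic lattice $\Z^3$.
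\end{definition}

A basic test for such an invariant is its behaviour under the two standard ways of making a knot more complicated. One is the connected sum. The other is the satellite construction: $K$ is a \emph{satellite} with \emph{companion} $K_0$ if $K_0$ is non-trivial and $K$ lies in a solid torus with core $K_0$, but in no ball inside this solid torus.

\begin{definition}[\textbf{Quasi-additive, quasi-monotone}]
A non-negative knot invariant $I$ is \emph{quasi-additive} if there is a constant $C$ such that
\[
C^{-1}\sum_{i=1}^m I(K_i)\le I(K_1\#\cdots\#K_m)\le C\sum_{i=1}^m I(K_i)
\]
for all $m$ and all non-trivial knots $K_1,\dots,K_m$. It is \emph{quasi-monotone} if there is a constant $C$ with $I(K_0)\le C\,I(K)$ whenever $K$ is a satellite with companion $K_0$.
\end{definition}

For the crossing number $\Cr$, the corresponding questions with $C=1$ are Problems 1.65 and 1.67 in Kirby's list \cite{Kirby}. Lackenby proved that $\Cr$ is quasi-additive \cite{La1} and quasi-monotone \cite{La2}. Lower bounds for the crossing number and the arc index of a satellite that involve the wrapping number have recently been given by Ketchell \cite{Ke}.

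For ropelength, the study of composite knots goes back to Katritch et al.\ \cite{KOPDS}. Their computations, and later those in \cite{CLR}, indicate that a connected sum needs slightly less rope than its factors together; see also \cite{CKS02}. Computations of this kind produce upper bounds. They cannot exclude that tying a second knot makes the first one much cheaper. The best general lower bound we know of passes through the crossing number. It combines Lackenby's theorems with the estimates
\[
\Cr(K)\le C\Rop(K)^{4/3},\qquad \Rop(K)\le C\Cr(K)\log^5\Cr(K)
\]
of Buck and Simon \cite{BS} and of Diao, Ernst, Por, and Ziegler \cite{DEPZ}. The exponent $4/3$ in the first estimate is sharp \cite{CKS98}, so this route loses a power even if the logarithm is removed.

We prove here that \emph{ropelength and lattice length are quasi-additive and quasi-monotone} (Theorems \ref{thm:sum} and \ref{thm:sat}). In the following table $K$ is either $K_1\#\cdots\#K_m$ or a satellite with companion $K_0$, and $R=\Rop(K)$.

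\begin{center}
\begin{tabular}{c||c|c}
Upper bound for & via crossing number & this paper\\ \hline
$\Rop(K_1)+\dots+\Rop(K_m)$ & $CR^{4/3}\log^5R$ & $CR$\\
$\Rop(K_0)$ & $CR^{4/3}\log^5R$ & $CR$
\end{tabular}
\end{center}

Why can one not simply cut a factor out of a tight composite knot? The sphere or torus along which one has to cut may be enormous, and it may pass through the same narrow gap very many times. A curve drawn on it need not leave room for any rope. Lackenby's remedy for diagrams is to put the surface in normal form with respect to a handle decomposition and to keep away from the regions where its sheets run parallel. We follow this strategy. To obtain a bound on \emph{length}, however, one needs a decomposition whose $0$- and $1$-handles are short in total. For a lattice curve of length $n$, the usual subdivision into dyadic cubes has $O(n)$ cells, but its edges have total length of order $n\log n$ even when the curve is a square.

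The idea that removes this logarithm has a parallel in the work of Strzelecki, Szuma\'nska, and von der Mosel \cite{SSM} on Menger curvature energies. They show that an energy bound confines a curve to a necklace of thin double cones, at a scale determined by the energy. This \emph{diamond property} yields an isotopic polygon and an excluded volume estimate. For a thick curve it holds below the thickness, whereas the logarithm comes from the scales above it. We use necklaces at those larger scales, allowing beads of different sizes and several strands in one bead. The role of the energy is taken by Jones's square function, which is bounded by length alone \cite{Jo,Ok}. The space around a necklace can be cut into balls at a cost proportional to its length, no matter how many scales are skipped.

Section \ref{sec:lattice} passes from polygons to lattice graphs. Section \ref{sec:scaffold} constructs the short decomposition (Theorem \ref{thm:scaffold}), which is the main new ingredient. Section \ref{sec:normal} adapts Lackenby's methods to it. In Section \ref{sec:main} both results are deduced from one statement about disjoint knot exteriors (Theorem \ref{thm:main}). The letter $C$ denotes universal constants that may change from line to line.

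\subsection{Open problems}
Our constants come from finiteness arguments and are not explicit. In particular, we do not decide whether $\Rop(K_1\#K_2)\ge\Rop(K_1)$ always holds. Nor does our bound for satellites improve with the wrapping number $w$. Is $\Rop(K)\ge c\,w^{3/2}\Rop(K_0)$, as bundles of $w$ parallel ropes suggest?

\section{Isotopies to lattice graphs}\label{sec:lattice}

\begin{definition}[\textbf{Sparse complexes}]
A finite simplicial complex, linearly embedded in $\R^3$, is \emph{$k$-sparse} if its simplices have diameter at most $k$ and every unit ball meets at most $k$ of them. We say \emph{sparse} when $k$ is a universal constant.
\end{definition}

No lower bound on angles or distances is required. Subcomplexes and barycentric subdivisions of sparse complexes are sparse. Suppose that $\nu$ convex polytopes have bounded diameter and boundedly many faces, and that boundedly many of them meet each unit ball. Then their union has a sparse triangulation with at most $C\nu$ simplices in which each polytope is a subcomplex. To get it, cut each unit cube by the planes defining the polytopes that meet it, take common refinements on the faces of the cubes, and cone off the cells in order of dimension.

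\begin{lemma}[\textbf{Straightening}]\label{lem:straight}
A $k$-sparse graph with $n$ edges and vertex degrees between $2$ and $4$ is ambient isotopic to a subgraph of the cubic lattice with at most $C(k)\,n$ edges.
\end{lemma}

\begin{proof}
Perturb the vertices into general position. The graph meets at most $C(k)n$ unit cubes, and it crosses each unit square in at most $k'=k'(k)$ interior points. Mark $k'$ rational points in the interior of each unit square, in a translation invariant way.

Shrink every unit cube, with its part of the graph, by the factor $1/2$ about its centre. Reconnect the graph by segments perpendicular to the faces. This preserves the isotopy class. Between two neighbouring cubes we now see a trivial braid. Replace it by a braid of straight segments leading to marked points of the original face, followed by its mirror image. By general position the segments are disjoint, and the two braids cancel.

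Each unit cube now contains a graph with a bounded number of straight edges, meeting the boundary only in marked points. There are finitely many combinatorial types of such graphs. For each type, the vertex positions that give an embedding form a semialgebraic set, which has finitely many path components \cite{BCR}. Thus only finitely many isotopy classes relative to the boundary occur. Represent all of them in one lattice $M^{-1}\Z^3$ with $M=M(k)$, insert these representatives, and rescale by $M$.
\end{proof}

The next fact is known \cite{CKS98,DEJ}. We include the short argument by polygonal models and excluded volume.

\begin{proposition}[\textbf{Rope and lattice}]\label{prop:rope}
For every knot type, $C^{-1}\lat(K)\le\Rop(K)\le2\lat(K)$.
\end{proposition}

\begin{proof}
Doubling a lattice polygon and rounding its corners by quarter circles gives a curve of thickness $1$. This proves the second inequality.

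For the first, divide a curve of thickness $1$ and length $L$ into equal arcs of length between $1/2$ and $1$. The inscribed polygon has the same knot type \cite[Theorem 2]{LSDR}. The normal tubes of radius $1$ around the arcs have disjoint interiors and volume at least $\pi/2$ each. If an edge meets a unit ball, the tube around its arc lies in the concentric ball of radius $3$. Hence at most $72$ edges meet any unit ball, and Lemma \ref{lem:straight} applies.
\end{proof}

\section{Necklaces of boxes and short scaffolds}\label{sec:scaffold}

Let $Z$ be a finite union of unit squares of the lattice $\Z^3$. Let $G$ be a union of edges of these squares such that $Z\setminus G$ is a surface. Using neighbourhoods in the maximum norm, we divide $\Sph$ into four parts:
\begin{itemize}
\item $H^0$ is the $\frac14$-neighbourhood of the lattice points on $G$, a union of cubes;
\item $H^1$ is what the $\frac18$-neighbourhood of $G$ adds to $H^0$, one square prism for each unit edge;
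\item $H^2$ is what the $\frac1{16}$-neighbourhood of $Z$ adds to $H^0\cup H^1$, one thickened surface for each component of $Z\setminus G$;
\item $H^3$ is the rest of $\Sph$.
\end{itemize}

\begin{definition}[\textbf{Scaffold}]
The pair $(Z,G)$ is a \emph{scaffold} if the components of $H^2$ are thickened discs, each running over some prism, and the components of $H^3$ are balls. The components of $H^i$ are then the $i$-handles of a handle decomposition of $\Sph$. The \emph{size} of the scaffold is the length of $G$.
\end{definition}

The $2$- and $3$-handles may be arbitrarily large; they do not count towards the size.

\begin{theorem}[\textbf{Short scaffolds}]\label{thm:scaffold}
Let $\Theta$ be a connected subgraph of the shifted lattice $(\Z+\frac12)^3$ with $n\ge1$ edges. There is a scaffold $(Z,G)$ of size at most $Cn$ such that, for each unit cube centred at a vertex of $\Theta$, its faces lie in $Z$ and its edges lie in $G$.
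\end{theorem}

Dyadic cubes are closed, $\ell(Q)$ is the side of $Q$, and $\lambda Q$ is the concentric cube of side $\lambda\ell(Q)$. If $Q$ meets $\Theta$, set
\[
\beta(Q):=\frac1{\ell(Q)}\min_{\Lambda}\ \max_{a\in\Theta\cap64Q}\dist(a,\Lambda),
\]
where $\Lambda$ ranges over all lines. We use the travelling salesman theorem of Jones \cite{Jo}, proved in all dimensions by Okikiolu \cite{Ok}. For a compact connected set $\Theta$ of length $n$ it gives
\begin{equation}\label{tst}
\sum_{Q\text{ dyadic},\ Q\cap\Theta\ne\emptyset}\beta(Q)^2\,\ell(Q)\le Cn.
\end{equation}
The theorem is usually stated with $3Q$ in place of $64Q$. Our version follows because $64Q\subset3Q'$ for the ancestor $Q'$ of $Q$ with side $32\ell(Q)$.

Fix $\eta:=2^{-14}$ and $\varepsilon:=\eta/25$. A dyadic cube $Q$ meeting $\Theta$ is called \emph{flat} if $\ell(Q)\ge2^{15}$ and $\beta(Q)\le\varepsilon$. The proof of the next lemma is a stopping time argument of the kind used by David and Semmes \cite{DS}.

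\begin{lemma}[\textbf{Necklace of boxes}]\label{lem:necklace}
Let $Q$ be flat, with side $\ell$. After a permutation of the coordinates, write $Q=I_0\times S$, and cut $Q$ into slabs $I_*\times S$ with $I_*$ dyadic of length $\eta\ell$. For each slab meeting $\Theta$ there are a partition of $I_*$ into dyadic intervals $I$ of length at least $2$, and rectangles $R_I\subset S$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $R_I$ is a union of dyadic squares of side $|I|$, at most $44$ in each direction. The rectangles of consecutive intervals have a common interior point.
\item[\rm(ii)] The boxes $I\times R_I$ cover the part of $\Theta$ in the slab.
\item[\rm(iii)] Call the dyadic cubes of side $|I|$ that make up the boxes \emph{beads}. The beads of all slabs that meet $\Theta$ and have side greater than $2$ have total side length at most
\[
\frac\ell2+C\sum_{Q'\in\mathcal D(Q)}\beta(Q')^2\ell(Q').
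\]
Here $\mathcal D(Q)$ consists of the dyadic cubes in $Q$ that meet $\Theta$ and lie in no bead.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Slabs.} Take a line within $\varepsilon\ell$ of all points of $\Theta\cap64Q$. Permute the coordinates so that the first component of its unit direction has modulus at least $1/\sqrt3$. For a closed interval $I\subset I_0$ put
\[
A_I:=\Theta\cap64Q\cap(I\times\R^2).
\]
Projection to the line shows that $\diam A_I\le\sqrt3\,|I|+6\varepsilon\ell$. Thus
\begin{equation}\label{narrow}
\diam A_I\le2|I|\qquad\text{if }|I|\ge\eta\ell.
\end{equation}
In particular $A_{I_0}$, which meets $Q$, stays away from the boundary of $64Q$. Since $\Theta$ is connected, each component of $A_{I_0}$ either is all of $\Theta$ or reaches one of the two planes $\partial I_0\times\R^2$. So the projection $J$ of $A_{I_0}$ to the first axis has at most two boundary points relative to $I_0$.

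Consider a slab meeting $\Theta$. Call $I_*$ \emph{full} if $I_*\subset J$, and \emph{partial} otherwise. At most four intervals are partial.

\emph{Step 2. Boxes.} A partial interval is left undivided. In a full interval we start with $I=I_*$ and bisect $I$ as long as
\begin{equation}\label{bisect}
|I|>2,\qquad A_I\cap Q\ne\emptyset,\qquad \diam A_I\le10|I|.
\end{equation}
The resulting \emph{final} intervals form the partition. Each of them satisfies $A_I\neq\emptyset$ and $\diam A_I\le20|I|$.

For $a\in\R^3$ let $\bar a$ be the point of $S$ nearest to $(a_2,a_3)$. Choose $a\in A_I$. Let $R_I$ be the union of the dyadic squares of side $|I|$ in $S$ whose distance from $\bar a$, in the maximum norm, is at most $21|I|$. Then $R_I$ contains a neighbourhood in $S$ of $\bar b$ for every $b\in A_I$. This gives (ii). It also gives (i), because for consecutive intervals $I,I'$ in a full interval the sets $A_I$ and $A_{I'}$ have a common point.

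\emph{Step 3. Counting.} The beads over partial intervals have total side length at most $4\cdot44^2\eta\ell\le\ell/2$. Every other bead counted in (iii) lies over a final interval $I$ with $\diam A_I>10|I|$. Call these intervals \emph{wide}. We estimate their total length in a full interval $I_*$.

For each integer $x\in I_*$ choose $p(x)\in A_{I_*}$ with first coordinate $x$. For a dyadic interval $I=[x,x']$ define the slope $s_I:=(p(x')-p(x))/|I|$. Its first component is $1$, and $|s_{I_*}|\le2$ by \eqref{narrow}. If $I$ was bisected, put
\[
b_I:=\frac1{|I|}\max_{a\in A_I}\big|a-p(x)-(a_1-x)s_I\big|,
\]
and choose a dyadic cube $Q_I\subset Q$ over $I$ that meets $A_I$. Then $Q_I\in\mathcal D(Q)$, and $A_I\subset64Q_I$ by \eqref{bisect}. We claim that
\begin{equation}\label{bbeta}
b_I\le40\,\beta(Q_I).
\end{equation}
Indeed, let $u=a-p(x)-(a_1-x)s_I$ with $a\in A_I$. We have $|u|\le10|I|$ and $|s_I|\le10$. The components of $u$ and $s_I$ orthogonal to an optimal line for $Q_I$ are at most $2\beta(Q_I)|I|$ and $2\beta(Q_I)$, respectively. Hence $|u\times s_I|\le40\beta(Q_I)|I|$. The first components of $u$ and $s_I$ are $0$ and $1$, so $|u\times s_I|\ge|u|$. This proves \eqref{bbeta}.

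The two halves of a bisected interval $I$ have slopes $s_I\pm h_I$ with $|h_I|\le2b_I$. Applying the parallelogram identity at each bisection, we obtain
\begin{equation}\label{orth}
\sum_{I\text{ final}}|I|\,|s_I-s_{I_*}|^2=\sum_{I\text{ bisected}}|I|\,|h_I|^2\le4\sum_{I\text{ bisected}}|I|\,b_I^2 .
\end{equation}
By \eqref{narrow}, a wide interval $I'$ is not $I_*$, so it is a half of a bisected interval $I$. Then
\[
10|I'|<\diam A_{I'}\le(|s_I|+4b_I)|I'|\le(|s_{I'}|+6b_I)|I'|.
\]
Therefore $8<|s_{I'}-s_{I_*}|+6b_I$, and so $64<2|s_{I'}-s_{I_*}|^2+72b_I^2$. Multiply by $|I'|$, sum, and use \eqref{orth} and \eqref{bbeta}:
\[
\sum_{I'\text{ wide}}|I'|\le C\sum_{I\text{ bisected}}\beta(Q_I)^2\,\ell(Q_I).
\]
The cubes $Q_I$ are distinct, and there are at most $44^2$ beads over each wide interval. This proves (iii).
\end{proof}

The beads may be far smaller than $Q$. Nevertheless two walls suffice to make the space around a necklace trivial.

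\begin{lemma}[\textbf{Walls}]\label{lem:walls}
For a flat cube $Q$ there are a union $Z_Q\subset Q$ of unit squares and a connected union $G_Q\subset Z_Q$ of unit edges such that:
\begin{enumerate}
\item[\rm(i)] the faces of $Q$ and of all beads lie in $Z_Q$, their edges lie in $G_Q$, and $G_Q$ has length at most $C\ell(Q)$;
\item[\rm(ii)] $Z_Q\setminus G_Q$ is a surface, and each of its components is contained in an embedded disc;
\item[\rm(iii)] the interior of each bead is a component of $Q\setminus Z_Q$, and all other components are contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Put the faces of all slabs and beads into $Z_Q$, and their edges into $G_Q$. The total length of these edges is at most $C\ell(Q)$, since the final intervals have total length at most $\ell(Q)$. Away from the edges the faces form a surface: if a point is interior to two faces, these are coplanar. Nothing more is done in slabs that miss $\Theta$.

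Fix a slab meeting $\Theta$, let $T$ be the union of its boxes, and write $(x,y,z)$ for the coordinates. The corners of the rectangles $R_I$ have even coordinates. For every endpoint $x$ of a final interval, we may thus choose a point $(f(x),g(x))$ with odd coordinates in the interior of the one or two adjacent rectangles. Extend $f$ and $g$ to step functions that jump only at midpoints of final intervals. Let $W_1$ and $W_2$ be the staircase surfaces $y=f(x)$ and $z=g(x)$ in the slab, completed by flat strips at the jumps. Both are discs made of unit squares, and they meet only in the interior of $T$ relative to the slab.

Add the closure of $(W_1\cup W_2)\setminus T$ to $Z_Q$. Add to $G_Q$ the intersections of $W_1$ and $W_2$ with the boundary of the slab and with the boundaries of its boxes. The long bends of the staircases are not added, since $Z_Q$ is a surface along them. Each wall meets the boundary of $I\times R_I$ in a loop of length at most $C|I|$. It meets the boundary of the slab in a loop of length at most $C\ell(Q)$, because $f$ and $g$ jump by at most $44|I|$ in $I$. Each loop meets the edges of its box or slab. The loops of consecutive boxes meet, and those of the first box meet those of the slab. So $G_Q$ is connected, and (i) holds. Property (ii) holds since outside $T$ the walls are disjoint surfaces, whose boundaries have been put into $G_Q$.

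The walls divide the complement of $T$ in the open slab into four open sets. Consider the one where $y>f(x)$ and $z>g(x)$; the other three are symmetric. As $(f(x),g(x))$ lies in the adjacent rectangles, each cross section $x=\text{const}$ of this set is closed under increasing $y$ or $z$ within the open square $S$. The cross section is also a union of open lattice cells. If it is non-empty, it is therefore star-shaped about the centre of the unit square in the upper right corner of $S$. Thus every component of our set deformation retracts to an open segment parallel to the first axis. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scaffold}]
After an integer translation, $\Theta$ lies inside a dyadic cube of side between $2$ and $2n+2$. Put its faces into $Z$ and its edges into $G$, and declare it \emph{active}. Treat each active cube $Q$ as follows.
\begin{enumerate}
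\item[(a)] If $\ell(Q)=2$, add the faces and edges of its eight unit cubes.
\item[(b)] If $\ell(Q)>2$ and $Q$ is not flat, add the faces and edges of its eight dyadic children. Those that meet $\Theta$ become active.
\item[(c)] If $Q$ is flat, add $Z_Q$ and $G_Q$. The beads that meet $\Theta$ become active.
\end{enumerate}
The process ends, and $\Theta$ is covered by active cubes of side $2$. So the unit cubes centred at its vertices have their faces in $Z$ and their edges in $G$.

\emph{The size.} The length of $G$ is at most $C\sigma$, where $\sigma$ is the sum of the sides of all active cubes. A dyadic cube of side at least $2$ that meets $\Theta$ contains a vertex of $\Theta$. So the active cubes of side less than $2^{15}$ contribute at most $Cn$ to $\sigma$. A non-flat active cube $Q$ of side at least $2^{15}$ has $\beta(Q)>\varepsilon$, and its children contribute at most $4\varepsilon^{-2}\beta(Q)^2\ell(Q)$. The families $\mathcal D(Q)$ of different flat active cubes are disjoint, because an active cube strictly inside $Q$ lies in a bead of $Q$. Lemma \ref{lem:necklace}(iii) and \eqref{tst} now give
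\[
\sigma\le Cn+\frac\sigma2+C\sum_Q\beta(Q)^2\ell(Q)\le\frac\sigma2+Cn .
\]
Hence $\sigma\le Cn$.

\emph{The handles.} At every stage $G$ is connected, $Z\setminus G$ is a surface, and all components of $\Sph\setminus Z$ are contractible. Each component of $H^3$ is thus a compact contractible $3$-manifold in $\Sph$, hence a ball.

Each component of $Z\setminus G$ lies in an embedded disc. It is therefore planar, and its frontier contains an edge of $G$. Let $F$ be its part outside $H^0\cup H^1$, and let $a\subset F$ be a curve parallel to a boundary component. The two copies of $a$ on the sides of the thickened surface bound disjoint discs in the balls of $H^3$. This produces a sphere that meets $Z$ exactly in $a$. The connected set $H^0\cup H^1$ lies on one side of the sphere, so $F$ has no further boundary component. Thus $F$ is a disc, and its boundary runs over a prism.
\end{proof}

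\section{Thin parts, thick parts, and cores}\label{sec:normal}

Let $\Theta$ and $(Z,G)$ be as in Theorem \ref{thm:scaffold}. Remove the $3$-handles of the unit cubes centred at vertices of $\Theta$, and the $2$-handles of the unit squares crossed by $\Theta$. Together they form a regular neighbourhood $U$ of $\Theta$. The remaining handles decompose the exterior $E$ of $\Theta$, which is irreducible since $\Theta$ is connected.

Let $\Sigma\subset E$ be a union of disjoint incompressible tori. By normal surface theory, in the form of \cite[Proposition 3.4]{La2}, we may assume after an isotopy that:
\begin{itemize}
\item $\Sigma$ misses the $3$-handles and meets each $2$-handle in parallel copies of its core disc;
\item $\Sigma$ meets each $1$-handle $D^1\times D^2$ in strips $D^1\times(\text{arc})$;
\item $\Sigma$ meets each $0$-handle in discs, and the boundary of each disc runs at most once along each band in which the $0$-handle meets a $2$-handle.
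\end{itemize}
There are boundedly many types of discs and strips in a handle. Cut the handles along $\Sigma$. A resulting piece is \emph{thin} if it lies between two consecutive discs or strips of the same type, and \emph{thick} otherwise. Each handle contains at most $C$ thick pieces.

The union of the thin pieces is Lackenby's \emph{parallelity bundle} \cite[Lemma 5.3]{La1}. On either side of $\Sigma$ it is an $I$-bundle over a compact surface, with horizontal boundary in $\Sigma$. Its vertical boundary consists of disjoint \emph{vertical annuli} with boundary on $\Sigma$, which separate it from the thick part. A piece of higher index attached to a thin piece is again thin. Consequently, each component of the thick part consists of thick $0$- and $1$-pieces with $2$- and $3$-handles attached, and the vertical annuli lie on the thick $0$- and $1$-pieces.

We may also assume that each strip, and each disc in a $0$-handle, consists of at most $C$ flat polygons. In the prisms we use straight arcs. The bands have finitely many shapes, so the boundary curves on a cube can be drawn with at most $C$ segments each. To span them, use the following device from \cite[Section 4]{La2}. Choose discs bounded by the curves on the surface of the cube, nested or disjoint. Shrink each towards the centre, larger discs further than those they contain, and join it radially to its curve.

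For the closure $M$ of a component of $E\setminus\Sigma$, let $\nu(M)$ be the number of thick $0$- and $1$-pieces in $M$. By Theorem \ref{thm:scaffold},
\begin{equation}\label{total}
\sum_M\nu(M)\le Cn.
\end{equation}
These pieces are polyhedra with boundedly many faces. Their union in $M$ therefore has a sparse triangulation with at most $C\nu(M)$ simplices. We take the vertical annuli and the attaching annuli of the thick $2$-handles, and of those in $U$, as subcomplexes.

\begin{definition}[\textbf{Frame}]
A compact $3$-manifold in $\Sph$ has a \emph{frame of size $\nu$} if it is obtained from a $3$-manifold $N\subset\R^3$ by attaching $2$-handles along disjoint annuli in $\partial N$, and then $3$-handles. Here $N$ is required to have a sparse triangulation with at most $\nu$ simplices, in which the annuli are subcomplexes.
\end{definition}

The following lemma is a version of the annular simplifications in \cite{La1,La2}.

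\begin{lemma}[\textbf{Discarding the thin part}]\label{lem:thin}
Suppose that $M$ is irreducible, is not an $I$-bundle over a compact surface, and meets $\Sigma$ in a single torus $\Sigma_M$. Suppose also that each vertical annulus in $M$ with essential boundary is parallel into $\Sigma_M$. Then $M$ is isotopic to a manifold $M'\subset M$ with a frame of size $C\nu(M)$. If $M$ contains $\partial E$, then the isotopy fixes $\partial E$, and $M'\cup U$ also has such a frame.
\end{lemma}

\begin{proof}
Since $\Sigma_M$ is incompressible, the two boundary curves of a vertical annulus are either both essential or both inessential in $\Sigma_M$.

An annulus of the first kind cuts off a product region. The region is unique, as $M$ is not a solid torus. An incompressible annulus inside such a region, with boundary on $\Sigma_M$, cuts off a smaller one. So these regions are nested or disjoint. Removing the maximal ones changes $M$ by an isotopy into a manifold $M_0$, bounded by a new torus $\Sigma_0$.

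All vertical annuli left in the interior of $M_0$ have inessential boundary. Their boundary curves cut $\Sigma_0$ into planar pieces and one piece $P$ of genus one. Cut $M_0$ along these annuli, and let $Y$ be the part containing $P$. It is a component either of the thin or of the thick part.

Let $A$ be one of these annuli on $\partial Y$, and let $D,D'\subset\Sigma_0$ be the discs bounded by its boundary curves. There are two cases.
\begin{itemize}
\item If $D\cap D'=\emptyset$, the sphere $A\cup D\cup D'$ bounds a ball in $M_0$. This ball is the side of $A$ away from $Y$, and it is a $2$-handle attached along $A$.
\item If $D'\subset D$, push the disc $A\cup D'$ slightly into the side of $A$ that contains $P$. By irreducibility it cuts off a ball, and this ball contains the other side $R$ of $A$. Removing $R$ has the same effect as removing the ball, up to a collar. So it changes $M_0$ only by an isotopy.
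\end{itemize}
The far sides of different annuli on $\partial Y$ are disjoint. Remove, one at a time, those of the second kind. The result $M'$ is $Y$ with $2$-handles attached along vertical annuli. None of the modifications involves $\partial E$.

If $Y$ were thin, its $I$-bundle structure would extend over these $2$-handles, and $M\cong M'$ would be an $I$-bundle. Hence $Y$ is thick, and the union $N$ of its $0$- and $1$-pieces gives the frame. Adding $U$ only attaches further $2$- and $3$-handles.
\end{proof}

To find cores we need a theorem of Lackenby \cite[Theorem 4.2]{La3}, as stated in \cite[Theorem 1.3]{La2}. A handle decomposition is \emph{affine} if its $0$- and $1$-handles are identified with polyhedra with convex faces, subject to three conditions. First, $0$- and $1$-handles are glued affinely along faces. Second, each component of the intersection of a $0$-handle with a $2$-handle, a $3$-handle, or the boundary is a union of faces. Third, each $1$-handle is the product of a convex polygon and an interval, attached at its ends, and it meets each $2$-handle in the product of disjoint sides of the polygon and the interval.

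\begin{theorem}[\textbf{Lackenby}]\label{thm:lackenby}
Let a solid torus have an affine handle decomposition. Assume that each $0$-handle meets the $1$-handles in at most $4$ components, and each $1$-handle meets the $2$-handles in at most $3$ components. Then there is a core curve in the $0$- and $1$-handles with the following properties. It meets each $1$-handle in at most $24$ straight arcs that respect the product structure, and each $0$-handle in at most $48$ arcs. The latter are simultaneously parallel to arcs in the boundary of the polyhedron, each of which meets each face in at most $6$ straight arcs.
\end{theorem}

\begin{lemma}[\textbf{Short cores}]\label{lem:core}
If a solid torus in $\Sph$ with core $K$ has a frame of size $\nu$, then $\lat(K)\le C\nu$.
\end{lemma}

\begin{proof}
Subdivide $N$ barycentrically twice. Push one boundary curve of each attaching annulus slightly into the annulus. The resulting curves avoid the vertices of $\partial N$, and together they cross each edge and each triangle of $\partial N$ at most once.

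Use the handle decomposition of $N$ dual to the triangulation. The $0$-handles are the tetrahedra, truncated along their vertices and edges. The $1$-handles are hexagonal prisms at the interior triangles. The $2$- and $3$-handles correspond to the interior edges and vertices.

Now attach the $2$-handles of the frame. The attaching annulus of a curve consists of the hexagons in the boundary triangles it crosses, and of the strips left by truncation along the boundary edges it crosses. These annuli are disjoint unions of faces. Finally attach the $3$-handles. We obtain an affine decomposition of a solid torus isotopic to the given one. Each $0$-handle meets at most four $1$-handles. Each $1$-handle meets the $2$-handles in at most three strips, one for each edge of its triangle.

Take the core given by Theorem \ref{thm:lackenby}. In each truncated tetrahedron, replace its arcs by the parallel boundary arcs, shrunk slightly towards the centre and joined radially to their endpoints. Collapse the product direction of the $1$-handles. This gives a polygon of type $K$ in $N$ with at most $C$ segments in each tetrahedron. It is sparse, and Lemma \ref{lem:straight} applies.
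\end{proof}

A \emph{spine} of a torus is an embedded graph whose complement in the torus is an open disc. A short spine need not contain a longitude, but it does control the core.

\begin{proposition}[\textbf{From a spine to the core}]\label{prop:spine}
Let $V_0\subset\Sph$ be a solid torus with non-trivial core $K$. If $\partial V_0$ has a spine $\Theta$ that is a lattice graph with $n$ edges, then $\lat(K)\le Cn$.
\end{proposition}

\begin{proof}
Translate $\Theta$ into the shifted lattice and take a scaffold for it. Enlarge $V_0$ by a collar to a solid torus $V$. After an isotopy fixing $\Theta$, we may assume that $U$ lies in the interior of $V$. Put $\Sigma:=\partial V$ and $M:=V\cap E$.

In $M$, the collar and the inner solid torus are joined only along the disc $D$ complementary to the spine. So $M$ is a boundary connected sum of $\Sigma\times[0,1]$ and a solid torus, where $\Sigma=\Sigma\times\{0\}$ and $D\subset\Sigma\times\{1\}$. In particular $M$ is irreducible and $\Sigma$ is incompressible in $M$. It is also incompressible outside $V$, because $K$ is non-trivial.

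An incompressible annulus in $M$ with boundary on $\Sigma$ can be isotoped off $D$ by an innermost disc argument. It then lies in $\Sigma\times[0,1]$, and so it is parallel into $\Sigma$. Finally, $M$ is not an $I$-bundle, since its two boundary components have genus $1$ and $2$.

Put $\Sigma$ in normal form. By Lemma \ref{lem:thin} and \eqref{total}, $V=M\cup U$ is isotopic to a solid torus with a frame of size $Cn$. Apply Lemma \ref{lem:core}.
\end{proof}

\section{Connected sums and satellites}\label{sec:main}

We can now prove the results announced in the introduction.

\begin{theorem}[\textbf{Connected sums}]\label{thm:sum}
There is a universal constant $C$ such that for all non-trivial knots $K_1,\dots,K_m$
\[
C^{-1}\sum_{i=1}^m\Rop(K_i)\le\Rop(K_1\#\cdots\#K_m)\le C\sum_{i=1}^m\Rop(K_i).
\]
The same holds for lattice length.
\end{theorem}

\begin{theorem}[\textbf{Satellites}]\label{thm:sat}
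There is a universal constant $C$ such that $\Rop(K_0)\le C\Rop(K)$ whenever $K$ is a satellite with companion $K_0$. The same holds for lattice length.
\end{theorem}

Every lower bound for the ropelength of a knot is thus inherited by its satellites, up to a constant. For example, Diao \cite{Di} proved that $\Cr(K_0)\le C\Rop(K_0)$ for alternating knots. This has the following consequence.

\begin{corollary}[\textbf{Alternating companions}]
If $K$ has an alternating companion or summand $K_0$, then $\Cr(K_0)\le C\Rop(K)$.
\end{corollary}

Both theorems follow from a single statement. We call $X\subset\Sph$ an \emph{exterior of $P$} if the closure of its complement is a solid torus with core $P$.

\begin{theorem}[\textbf{Disjoint exteriors}]\label{thm:main}
Let $X_1,\dots,X_r\subset\Sph\setminus K$ be pairwise disjoint exteriors of non-trivial prime knots $P_1,\dots,P_r$. If all tori $\partial X_j$ are incompressible in $\Sph\setminus K$, then
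\[
\sum_{j=1}^r\lat(P_j)\le C\lat(K).
\]
\end{theorem}

\begin{proof}
Represent $K$ by a polygon $\Theta$ with $n=\lat(K)$ edges in the shifted lattice. Take a scaffold from Theorem \ref{thm:scaffold}, and put $\Sigma:=\bigcup_j\partial X_j$ in normal form in $E$. By \eqref{total} it suffices to show that
\begin{equation}\label{goal}
\lat(P_j)\le C\nu(X_j)\qquad\text{for each }j.
\end{equation}

Suppose first that some vertical annulus in $X_j$ has essential boundary and is not boundary parallel. Such an annulus in a knot exterior either is meridional and splits the knot as a non-trivial connected sum, or is the cabling annulus of a cable or torus knot \cite{Si}, \cite[Chapter 15]{BZ}. Since $P_j$ is prime, it is a cabling annulus. Its boundary curves then have integer slope, so they are knots of type $P_j$. They lie in a sparse complex with at most $C\nu(X_j)$ simplices, and \eqref{goal} follows from Lemma \ref{lem:straight}.

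Otherwise we apply Lemma \ref{lem:thin}. The manifold $X_j$ is irreducible. It is not an $I$-bundle, because an orientable $I$-bundle bounded by one torus is a solid torus or contains a Klein bottle. We obtain an exterior $X'$ of $P_j$ with a frame $N$ of size $C\nu(X_j)$.

The part of the torus $\partial X'$ outside $N$ consists of disjoint open discs, which are sides of $2$-handles. Hence the edges of $N$ on $\partial X'$ form a graph whose complementary regions in $\partial X'$ are all discs. Delete edges between different regions until one region is left, and then delete free ends. What remains is a spine of $\partial X'$ with vertex degrees between $2$ and $4$. It is sparse and has at most $C\nu(X_j)$ edges.

By Lemma \ref{lem:straight}, an ambient isotopy takes this spine to a lattice graph with at most $C\nu(X_j)$ edges. Proposition \ref{prop:spine}, applied to the image of the solid torus complementary to $X'$, gives \eqref{goal}. That proposition uses a new scaffold, built for the spine alone, so the bound involves $\nu(X_j)$ and not $n$.
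\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sum} and \ref{thm:sat}]
By Proposition \ref{prop:rope} it is enough to consider lattice length. This invariant is subadditive. Indeed, rotate and translate two oriented lattice polygons so that a rightmost edge of one faces a leftmost edge of the other at distance $1$, with opposite directions. Replacing these two edges by the two edges joining their ends gives
\begin{equation}\label{sub}
\lat(K\#K')\le\lat(K)+\lat(K').
\end{equation}
This proves the upper bound in Theorem \ref{thm:sum}.

Let $K=K_1\#\cdots\#K_m$, and let $P_1,\dots,P_r$ be all prime factors of the $K_i$, with repetitions. There are disjoint balls in which $K$ runs through arcs knotted as $P_1,\dots,P_r$. Removing a tube around $K$ from these balls leaves disjoint exteriors $X_j$ of the $P_j$. The torus $\partial X_j$ is incompressible in $X_j$ since $P_j$ is non-trivial. It is incompressible on the other side since $K$ has winding number one in the solid torus there. By \eqref{sub} and Theorem \ref{thm:main},
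\[
\sum_{i=1}^m\lat(K_i)\le\sum_{j=1}^r\lat(P_j)\le C\lat(K).
\]

Finally, let $K$ be a satellite in a solid torus $V$ with core $K_0=P_1\#\cdots\#P_r$, where the $P_j$ are prime. As above, $\Sph\setminus V$ contains disjoint exteriors $X_j$ of the $P_j$ with incompressible boundaries. The torus $\partial V$ is incompressible in $\Sph\setminus K$, because $K_0$ is non-trivial and $K$ lies in no ball in $V$. So $\pi_1(\Sph\setminus V)$ injects into $\pi_1(\Sph\setminus K)$, and the tori $\partial X_j$ remain incompressible in $\Sph\setminus K$. Using \eqref{sub} and Theorem \ref{thm:main} once more, we conclude that
\[
\lat(K_0)\le\sum_{j=1}^r\lat(P_j)\le C\lat(K).\qedhere
\]
\end{proof}

\end{document}
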